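\documentclass[10pt]{article}
\usepackage{amsmath,latexsym,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\proof}{\noindent{\sc Proof : }}
\newcommand{\qed}{{\sc Q.e.d.}\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\begin{document}
\title{Hitchin Representations, Simple Roots and Actions of Surface Groups on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Hitchin representation of a closed surface group acts on its limit curve by diffeomorphisms with H\"older derivatives. We determine the $C^1$ closure of these actions for the groups $PSp(n,\R)$, with $n$ unbounded: it contains every Anosov action on the circle in which each element has the same multiplier as its inverse, and no other Anosov action. More precisely, every reversible H\"older length function of entropy one is a uniform limit of simple root lengths. No rescaling is involved. In particular, the boundary action of every negatively curved metric is a limit of Hitchin actions.
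\end{abstract}

\section{Introduction}

Let $\Gamma$ be the fundamental group of a closed oriented surface $S$ of genus at least two. Following \cite{L2}, an action $\sigma$ of $\Gamma$ on the circle is {\em $H$-Fuchsian}, or {\em Anosov}, if it is by $C^1$ diffeomorphisms with H\"older derivatives and is bi-H\"older conjugate to the action on $\partial_\infty\Gamma$. Its {\em spectrum} is
$$\ell_\sigma(\gamma)=-\log\sigma(\gamma)'(\gamma^+),$$
where $\gamma^+$ is the attracting fixed point of $\gamma$. We say $\sigma$ is {\em reversible} if $\ell_\sigma(\gamma)=\ell_\sigma(\gamma^{-1})$ for all $\gamma$. Up to $C^1$ conjugacy, Anosov actions form an infinite dimensional space, the {\em highest Teichm\"uller space} of Tholozan \cite{Th}.

Let $\rho$ be a Hitchin representation in $PSL(n,\R)$ \cite{H1}, and let $r_1>\dots>r_n$ be the moduli of the eigenvalues of $\rho(\gamma)$. The {\em simple root lengths} are
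$$\ell^\rho_j(\gamma)=\log(r_j/r_{j+1}).$$
The action of $\rho$ on its limit curve is Anosov, with spectrum $\ell_1^\rho$ \cite{L1,L2,PS}. We call it a {\em Hitchin action}. It is reversible when $n$ is even and $\rho$ takes values in $PSp(n,\R)$. We then call it {\em symplectic}.

In \cite{L2}, Labourie embeds all Hitchin components in one character variety, for the group $C^{1,h}(S^1)\rtimes \mathrm{Diff}^h(S^1)$. He asks for the closure of their union, and whether it contains the negatively curved metrics. The periods of the cross ratio of $\rho$ have entropy at most $1/(n-1)$ \cite{PS}, so the component in $C^{1,h}(S^1)$ diverges with $n$. The component in $\mathrm{Diff}^h(S^1)$, which is the Hitchin action, need not diverge. We determine its limits in the symplectic case.

\subsubsection*{The closure of Hitchin actions}

\begin{theorem}\label{action}
An Anosov action is reversible if and only if it is a limit, in the $C^1$ topology, of actions which are $C^1$ conjugate to symplectic Hitchin actions.
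\end{theorem}

Fix a hyperbolic metric $g_0$ on $S$. A {\em length function} is a function $\ell(\gamma)=\int_\gamma\alpha$, where $\alpha$ is a positive H\"older function on the unit tangent bundle, integrated along the closed geodesic of $\gamma$. Its {\em entropy} is the exponential growth rate of the number of conjugacy classes with $\ell\leq T$. Potrie and Sambarino \cite{PS} proved that simple root lengths have entropy one. Our main result says that a reversible length function needs no other property to be a limit of them.

\begin{theorem}\label{main}
Let $\ell$ be a length function of entropy one with $\ell(\gamma)=\ell(\gamma^{-1})$ for all $\gamma$. There exist Hitchin representations $\rho_n$ in $PSp(n,\R)$, for $n$ even, such that for every $j\geq1$
$$\lim_{n\to\infty}\ \sup_{\gamma\neq1}\Big|\frac{\ell_j^{\rho_n}(\gamma)}{\ell(\gamma)}-1\Big|=0 .$$
\end{theorem}

\begin{coro}\label{metric}
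Let $g$ be a smooth negatively curved metric on $S$. Its boundary action is a limit of Hitchin actions in the sense of Theorem \ref{action}. The logarithms of the unstable eigenvalues of its closed geodesics are uniform limits of simple root lengths in the sense of Theorem \ref{main}.
\end{coro}

\begin{coro}\label{finite}
Let $\gamma_1,\dots,\gamma_k$ represent distinct primitive unoriented closed geodesics. As $\rho$ runs over Hitchin representations of all ranks, the vectors $(\ell_1^\rho(\gamma_i))_i$ are dense in $\R_+^k$.
\end{coro}

\subsubsection*{Earlier work and method}

Simple root flows are studied in \cite{PS,BCLS}. Hitchin \cite{H2} proposed a model of the large $n$ limit by folded hyperk\"ahler metrics, and Biquard \cite{Bi} constructed these metrics near the Fuchsian point. Labourie and Wentworth \cite{LW} computed large $n$ asymptotics along the Fuchsian locus. Reid \cite{R} studied limits of rescaled spectral radii in fixed rank. We know of no earlier result on limits of Hitchin actions of unbounded rank.

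We first realise $\ell$, up to a small error, by the Lyapunov exponents of a special Finsler metric. We then quantise this metric. The holonomy along a geodesic becomes a large scalar times the evolution operator of a harmonic oscillator, and the spectral gaps of this operator are the Lyapunov exponent.

The quantisation starts from a cyclic Higgs bundle \cite{Ba} whose differential has equidistributed zeros. Limits of such differentials, in fixed rank, appear in the work of Miyatake \cite{M}. We use the monotonicity of Dai and Li \cite{DL}, and a version, uniform in $n$, of the decoupling of Collier and Li \cite{CL}. Where the connection is almost abelian we twist it by closed forms on its sheets, an idea taken from the abelianisation of Gaiotto, Moore and Neitzke \cite{GMN}.

We do not treat nonreversible actions. A restriction is to be expected there, since the measure of maximal entropy of $\ell_1^\rho$ is the Liouville current of $\rho$ \cite{BCLS}, and such currents are null-homologous (see \cite{R}). Is this the only restriction on limits of Hitchin actions?

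\subsubsection*{Structure of the article}
\begin{itemize}
\item[\bf\ref{slength}.]{\em Length functions and actions on the circle.} We deduce the other statements from Theorem \ref{main}.
\item[\bf\ref{swave}.]{\em Wave forms.} We define the Finsler metrics that we can quantise.
\item[\bf\ref{sreal}.]{\em From length functions to wave forms.} We prescribe their Lyapunov exponents.
\item[\bf\ref{score}.]{\em Concentrating the curvature.} We make them round near small discs and flat elsewhere.
\item[\bf\ref{stoda}.]{\em Cyclic Higgs bundles of large rank.} We estimate solutions of the Toda equations.
\item[\bf\ref{squant}.]{\em A Quantisation Theorem.} We build the representations.
\item[\bf\ref{sproof}.]{\em Proof of Theorem \ref{main}.}
\end{itemize}

\section{Length functions and actions on the circle}\label{slength}

Let $M$ be the bundle of oriented tangent directions of $S$. We identify it with the unit tangent bundle of any metric conformal to $g_0$. Let $\phi_t$ be the geodesic flow of $g_0$ and $X$ its generator. For $z\in\HH$ and $y\in\partial\HH$, let $v(z,y)$ be the direction from $z$ to $y$, and $z_t$ the point at distance $t$ in this direction.

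\subsection{Patterson measures}
For a H\"older function $\alpha$ on $M$, set
$$C_\alpha(z,z',y)=\lim_{w\to y}\Big(\int_{z'}^w\alpha-\int_z^w\alpha\Big).$$
We use the following facts \cite{Le,PPS,Th}. If $\alpha$ is positive and its periods have entropy one, there is a $\Gamma$-equivariant family of finite measures $\nu_z$ on $\partial\HH$, unique up to a scalar, with $d\nu_z/d\nu_{z'}=\exp C_\alpha(z,z',\cdot)$. These measures have full support and no atoms. Fix an origin $o$. In the coordinate given by the distribution function of $\nu_o$, the group $\Gamma$ acts by $C^1$ diffeomorphisms. We call this action $\sigma_\alpha$. The spectrum of an Anosov action is a length function $\int_\gamma\alpha$ of entropy one, and the action is $C^1$ conjugate to $\sigma_\alpha$.

\subsection{Proof of Theorem \ref{action}}
Multipliers converge under $C^1$ convergence, so a limit of symplectic Hitchin actions is reversible. The converse follows from Theorem \ref{main} and the next proposition.

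\begin{proposition}
Let $\alpha_n$ and $\alpha$ define length functions of entropy one whose ratios tend uniformly to $1$. After $C^1$ conjugations, $\sigma_{\alpha_n}$ converges to $\sigma_\alpha$ in the $C^1$ topology.
\end{proposition}
\proof Periodic measures are dense among invariant measures. Hence the averages of $\alpha_n-\alpha$ over orbit segments of length $L\geq L_n$ tend uniformly to $0$, for suitable $L_n$. Let $C_n=C_{\alpha_n-\alpha}$ and $u_n(z,y)=\frac1L\int_0^LC_n(z_t,z,y)\,dt$. Then
$$C_n(z,z',y)+u_n(z,y)-u_n(z',y)=\frac1L\int_0^LC_n(z_t,z'_t,y)\,dt .$$
The point $z'_t$ is asymptotic to $z_{t+s}$ for some $|s|\leq d(z,z')$. So, if $L$ grows fast enough with $n$, the right side tends to $0$ uniformly in $y$.

Multiply the Patterson measure of $\alpha_n$ at $o$ by $e^{u_n(o,\cdot)}$ and normalise it. This conjugates $\sigma_{\alpha_n}$ by a $C^1$ diffeomorphism. For each $\gamma$, the Radon--Nikodym derivatives of the new measures converge uniformly to that of $\nu_o$. By uniqueness, the measures converge weakly to $\nu_o$. Their distribution functions and the inverses of these therefore converge uniformly. \qed

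\subsection{Proof of the corollaries}
The boundary action of a negatively curved metric is Anosov \cite{L2}, and its multipliers are the eigenvalues of the Poincar\'e maps. It is reversible because the geodesic flow is reversible and preserves volume. This gives Corollary \ref{metric}.

For Corollary \ref{finite}, consider the convex set of smooth positive flip invariant functions with given periods on the $\gamma_i$. The entropy is continuous on this set. It is close to $0$ for functions which are very large away from the $\gamma_i^{\pm1}$, and large for functions which are very small away from them. So it takes the value one.

\section{Wave forms}\label{swave}

Let $g$ be a smooth metric conformal to $g_0$, with curvature $K$, area form $dA$ and connection form $\eta$ on $M$, so that $d\eta=-K\,dA$. Let $V$ generate the rotation of the fibres. A prime denotes the derivative along $V$. The {\em round form} is $\lambda_g(p)=g(p,\cdot)$, where the direction $p$ is seen as a unit vector.

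\begin{definition}{\sc [Wave form]}
A {\em wave form} for $g$ is a smooth bundle map $\lambda:M\to T^*S$, also seen as a one-form on $M$, such that
\begin{itemize}
\item[\rm(W1)] $\lambda$ is a sum of {\em modes} $\lambda_m$, with $m$ odd and $|m|\leq d$ for some $d$, where $\lambda_m(e^{is}p)=e^{ims}\lambda_m(p)$;
\item[\rm(W2)] $\lambda$ is {\em closed}: $d\lambda$ vanishes on $\ker\eta$, that is, $d\lambda=\eta\wedge\lambda'$;
\item[\rm(W3)] $\lambda'\wedge\lambda''>0$ and $g(\lambda',\lambda_g')>0$.
\end{itemize}
\end{definition}

\subsection{Orbits and Jacobi matrices}
In each cotangent plane, $\lambda$ is a centrally symmetric curve of positive curvature. Hence $F(w)=\max_p\lambda(p)(w)$ is a Finsler metric. By (W2), its geodesics are the projections of the orbits of the horizontal vector field $Y$ with $\lambda(Y)=1$ and $\lambda'(Y)=0$. Put
$$\mu=-\lambda''(Y)=\frac{\lambda'\wedge\lambda''}{\lambda\wedge\lambda'},\qquad \kappa=\frac{-K\,dA}{\lambda\wedge\lambda'} .$$
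For a variation of orbits $J$, let $a=\eta(J)$ and $b=\lambda'(J)=d\lambda(V,J)$. We have $\dot a=d\eta(Y,J)$ and $\dot b=d\lambda([Y,V],J)$, that is
\begin{equation}\label{jacobi}
\dot b=\mu a,\qquad \dot a=\kappa b .
\end{equation}
The {\em Jacobi matrix} $P(c)$ of an orbit segment $c$ sends the initial value of $(b,a)$ to its final value.

We also use {\em rough wave forms}. These are continuous, odd, $C^1$ along the fibres, and satisfy (W2) as distributions. We require $\lambda'=\varrho\,dA(Z,\cdot)$, where $\varrho$ is positive and continuous, and $Z$ is a $C^1$ horizontal unit field which makes an acute angle with $p$ and satisfies $dA(Z,Z')>0$. We then read $\lambda'\wedge\lambda''$ as $\varrho^2dA(Z,Z')\,dA$. The field $Y$ is a multiple of $Z$, and (\ref{jacobi}) still holds.

\begin{definition}{\sc [Approximation]}
Wave forms $(g_i,\lambda_i)$ {\em approximate} $(g,\lambda)$ if every sequence of orbit segments $c_i$ of $Y_i$, of bounded length, has a subsequence along which $c_i$ converges uniformly to an orbit segment $c$ of $Y$ and $P(c_i)$ converges to $P(c)$.
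\end{definition}
This holds, for instance, when $Y_i$, $\mu_i$ and $\kappa_i$ converge uniformly.

\subsection{Two lemmas}

\begin{lemma}\label{chord}
There is $c>0$ such that $\lambda^t=(1-t)\lambda_g+t\lambda$ satisfies $|\lambda^t(p_1)-\lambda^t(p_2)|\geq c\,d(p_1,p_2)$ for all $t\in[0,1]$ and all $p_1,p_2$ in the same fibre. The same $c$ works for nearby wave forms.
\end{lemma}
\proof Let $0<p_2-p_1\leq\pi$. The direction of the chord of $\lambda$ lies between the tangents at its ends. By (W3), its angle with the chord of $\lambda_g$ is less than $\frac\pi2+\frac12(p_2-p_1)\leq\pi$. So no chord of $\lambda^t$ vanishes. Nor does its derivative, by (W3). We conclude by compactness. \qed

A mode of index $m$ is a one-form on $S$ with values in a power of the tangent line bundle. Condition (W2) says that each mode is killed by the covariant differential $d_g$. On a flat annulus of holonomy angle $\theta$, with $e^{im\theta}\neq1$, a closed mode has a unique primitive.

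\begin{lemma}\label{correct}
Fix $g$ and $m\neq0$. If $g'=e^{2f}g$ with $df$ uniformly small, every two-form $e$ with values in this line bundle can be written $d_{g'}\zeta$, with $\|\zeta\|_{C^0}\leq C\|e\|_{C^0}$. The form $\zeta$ satisfies interior elliptic estimates.
\end{lemma}
\proof Take $\zeta=d_{g'}^*(d_{g'}d_{g'}^*)^{-1}e$, with adjoints computed for $g$. The bundle has nonzero degree, hence no parallel section, so $d_gd_g^*:W^{2,4}\to L^4$ is invertible. The two connections differ by a multiple of the small coclosed form $*df$, so $d_{g'}d_{g'}^*$ is a small perturbation of $d_gd_g^*$. \qed

\section{From length functions to wave forms}\label{sreal}

In this section, $\alpha$ is smooth, positive and flip invariant. We assume that its periods have entropy one and that $|X\alpha|<\alpha^2$.

\begin{theorem}\label{realise}
There are a rough wave form $\lambda_*$ for $g_0$, an orbit equivalence $h$ from its flow to $\phi_t$, homotopic to the identity, and a constant $C$, such that for every orbit segment $c$ of length at least one
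\begin{equation}\label{entries}
C^{-1}e^{\int_{h(c)}\alpha}\leq P_{ij}(c)\leq C\,e^{\int_{h(c)}\alpha}\qquad(1\leq i,j\leq2).
\end{equation}
Moreover, $\lambda_*$ is approximated by wave forms for $g_0$.
\end{theorem}

\subsection{An angle function}
Let $E(z,y)=\exp C_\alpha(z,o,y)$. Since $\phi_t$ contracts stable horocycles exponentially, $\log E$ is smooth in $z$, and its derivatives are bounded and continuous in $(z,y)$. For large $L$, put
$$E_L(z,y)=e^{-L}E(z_L,y).$$
In the upper half plane with $y=\infty$, the map $z\mapsto z_L$ is $(s,t)\mapsto(s,e^Lt)$. So the $z$-derivatives of $\log E_L$ are bounded independently of $L$. Along the geodesic going to $y$,
\begin{equation}\label{convex}
\dot E_L/E_L=\alpha,\qquad \ddot E_L/E_L=\alpha^2+X\alpha ,
\end{equation}
the right sides being evaluated at $\phi_Lv(z,y)$. Both are bounded below by a positive constant.

\begin{lemma}
As $L\to\infty$, the measure $E_L(z,\cdot)\nu_o$ converges weakly, uniformly in $z$, to a fixed multiple of the visual measure of $z$.
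\end{lemma}
\proof Given a unit vector $v$, let $z(s)$ and $y(s)$ be the base point and the forward end of the vector at parameter $s$ on its unstable horocycle. Pulling back $E(z(s),y)\nu_o(dy)$ by $s\mapsto y(s)$ gives a measure $m_v$ on $\R$. The function $v\mapsto m_v[0,1]$ is continuous on $M$. Its integral over the horocyclic arc $[0,T]$ is $m_v[0,T]+O(1)$. The horocycle flow is uniquely ergodic \cite{F}, so $m_v[0,T]/T$ tends uniformly to a positive constant.

Since $\log E_L$ is uniformly Lipschitz in $z$, the measure $E_L(z(0),\cdot)\nu_o$ gives the arc $y([0,s])$ the mass $e^{-L}m_{\phi_Lv}[0,e^Ls]\,(1+O(s))$. The visual measure of this arc is proportional to $s(1+O(s))$. The lemma follows. \qed

Let $\vartheta(z,\cdot)$ be the orientation preserving homeomorphism from $\partial\HH$ to the circle of directions at $z$ that sends $E_L(z,\cdot)\nu_o$ to a multiple of arc length. We normalise it so that the angle from $v(z,y)$ to $\vartheta(z,y)$ has visual mean zero. The map $\vartheta$ is equivariant. It is $C^1$ in $y$ for the coordinate given by $\nu_o$, as are its $z$-derivatives. Up to the factor $2\pi$, the derivative $\vartheta_y$ is $E_L$ divided by the total mass.

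By the lemma, the angle from $v$ to $\vartheta$ tends uniformly to $0$, and the total mass tends to a constant. Their $z$-derivatives of all orders are bounded, so these derivatives tend to $0$ by interpolation. Hence (\ref{convex}) holds for $\vartheta_y$, up to $o(1)$, along curves that are $C^2$ close to a geodesic going to $y$.

\subsection{A horizontal flow}
For $x\neq y$, the set
$$c_{xy}=\{z:\ \vartheta(z,y)=-\vartheta(z,x)\}$$
is a smooth curve, $C^\infty$ close to the geodesic from $x$ to $y$. Indeed, the angle between $v(z,y)$ and $-v(z,x)$ vanishes exactly on that geodesic, with normal derivative $\pm2$. Parametrise $c_{xy}$ by arc length $t$ and lift it by $\vartheta(\cdot,y)$.

Let $H=[V,X]$. The velocity of the lift is $c_1X+c_2H+c_3V$, with $(c_1,c_2,c_3)$ close to $(1,0,0)$. Move the point of parameter $t$ by the flow of $H$ for a time $\beta(t)$. The $V$-component of the velocity becomes $c_3\cosh\beta\pm c_1\sinh\beta$, which vanishes for a unique small $\beta(t)$. We get horizontal curves $\Psi_{xy}$, hence an equivariant map $\Psi$ defined on $\{(x,y,z):z\in c_{xy}\}$. It is $C^1$, as are its $t$-derivatives. The flip exchanges $\Psi_{xy}$ and $\Psi_{yx}$.

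Let $J_+$ be the variation of $\Psi$ with $y$, and $a_+=\eta(J_+)$. Differentiating the equation of $c_{xy}$ shows that the curve moves normally by $\pm\vartheta_y(z,y)(\frac12+o(1))$. Its lift is $-\vartheta(\cdot,x)$, and the flow of $H$ for the small time $\beta$ changes $\eta$ by $o(1)$. Therefore
$$a_+=\vartheta_y(z,y)\,(\tfrac12+o(1)),$$
where $o(1)$ tends to $0$ with all its $t$-derivatives. Likewise, the variation with $x$ gives $a_-=\vartheta_y(z,x)(\frac12+o(1))$. We now fix $L$ so large that, by (\ref{convex}),
\begin{equation}\label{signs}
a_\pm>0,\qquad \dot a_+>0>\dot a_-,\qquad \ddot a_\pm>0,
\end{equation}
with $|\dot a_\pm|/a_\pm$ bounded above and below.

Since the curves are horizontal, $\dot a=dA(\dot\Psi,J)$ for every variation $J$. By (\ref{signs}), $J_+$, $J_-$ and $\dot\Psi$ are independent. So $\Psi$ is a local diffeomorphism. It is uniformly close to the homeomorphism which projects $z$ to the geodesic from $x$ to $y$ and takes the tangent vector there. Passing to the compact quotients, $\Psi$ is a covering of degree one, hence a diffeomorphism. The curves $\Psi_{xy}$ are thus the orbits of a $C^1$ horizontal unit field $Z$ on $M$, uniformly close to $X$. Comparing the two homeomorphisms gives $h$.

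At a given time, a suitable positive combination of $J_+$ and $J_-$ has $\dot a=0$. It is then a positive multiple of $V$ modulo $Z$, and $\ddot a>0$ says that $dA(Z,Z')>0$.

\subsection{Proof of Theorem \ref{realise}}
Consider the measure on pairs $(x,y)$ with density $E(z,x)E(z,y)$ with respect to $\nu_o\otimes\nu_o$, where $z$ lies on the geodesic from $x$ to $y$. Since $\alpha$ is flip invariant, this density does not depend on $z$. The measure is symmetric and $\Gamma$-invariant. Through $\Psi$, it gives a continuous closed two-form on $M$ with kernel $Z$. As $Z$ is horizontal, this form is $\eta\wedge\lambda_*'$, where $\lambda_*'=\varrho\,dA(Z,\cdot)$ with $\varrho>0$.

By symmetry, $\lambda_*'$ is odd. Let $\lambda_*$ be its odd primitive along the fibres. The equation $d(\eta\wedge\lambda_*')=0$ says that all modes of $\lambda_*'$ are closed. So $\lambda_*$ is a rough wave form.

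The coefficients $\mu$ and $\kappa$ are positive and continuous, so the four entries of $P(c)$ are comparable when $c$ has length at least one. For the solution $J_+$, the numbers $a$ and $b$ are both comparable to $E(z,y)$ up to a constant factor along the orbit. This proves (\ref{entries}).

It remains to smooth $\lambda_*$. Convolve it along the fibres with an even bump function $k$ of width $\epsilon$, obtaining $\lambda_\epsilon$. This preserves (W2), and $\lambda_\epsilon$, $\lambda_\epsilon'$ converge uniformly. Since $\varrho$ is continuous and $Z$ is $C^1$,
$$\lambda_\epsilon'\wedge\lambda_\epsilon''=\iint k(s)k'(s')\big[\varrho^2dA(Z,Z')(s-s')+o(\epsilon)\big]\,ds\,ds'\;dA .$$
This tends uniformly to $\varrho^2dA(Z,Z')\,dA$. Next, truncate the Fourier series of $\lambda_\epsilon$. Finally, mollify each of the remaining modes on $S$. Their differentials become uniformly small, and Lemma \ref{correct} restores (W2). Each step changes $Y$, $\mu$ and $\kappa$ arbitrarily little. \qed

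\section{Concentrating the curvature}\label{score}

\begin{definition}{\sc [Cores]}
A wave form $(g,\lambda)$ {\em has cores} if there are at least two disjoint $g_0$-balls $B(z_i,3r)$ such that
\begin{itemize}
\item $K<0$ on the {\em cores} $B(z_i,r)$, and $K=0$ elsewhere;
\item $\lambda=\lambda_g$ on the balls $B(z_i,2r)$;
\item each core has total curvature greater than $-\pi/d$, with $d$ as in {\rm(W1)}.
\end{itemize}
\end{definition}

\begin{theorem}\label{cores}
Every wave form $\lambda$ for $g_0$ is approximated by wave forms with cores.
\end{theorem}

\subsection{The local model}
For $z\in S$, let $\Lambda^0$ and $\Lambda^1$ be the curves $\lambda_{g_0}$ and $\lambda$ in $T_z^*S$. We join them by curves $\Lambda^s$ satisfying (W1) and (W3). To do so, interpolate linearly the support functions, and also the normal angles as functions of $p$. Then truncate the Fourier series at a large order $d$, independent of $z$ and $s$.

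Choose a function $s(t)$ equal to $0$ for $t\leq3r_0$ and to $1$ for $t\geq\frac12$, with $|t\,\dot s(t)|$ very small. This is possible for small $r_0$. For $y\in T_zS$, put
$$w_z(y,p)=\Lambda^{s(|y|)}(p)(y).$$
Then $d_yw_z$ is close to $\Lambda^{s(|y|)}$, so it satisfies (W3). Fix also a smooth radial function $\beta\geq0$ on the plane, of integral one, positive exactly on $\{|y|<r_0\}$. Let $G(b)=\int\beta(t,b)\,dt$. Constants below may depend on these choices, but not on the small parameter $\delta$.

\subsection{Choosing the centres}
Take a Poisson process of intensity $\delta^{-2}$ on $(S,g_0)$, and delete each point that has another one within $2\delta$. The remaining points $z_i$ are $2\delta$-separated and have a constant intensity $I\asymp\delta^{-2}$. Their restrictions to sets at distance greater than $4\delta$ are independent. Cut $S$ into cells $Q$ of size comparable to $\delta$, and group these in a bounded number of independent families. Hoeffding's inequality gives
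\begin{equation}\label{hoeff}
\mathbb P\Big(\Big|\sum_if(z_i)-I\!\int f\Big|>t\Big)\leq C\exp\Big(\frac{-t^2}{C\sum_Q\sup_Qf^2}\Big).
\end{equation}

Let $\theta$ be the area of $S$ divided by the number of points. With high probability, $\theta I=1+O(\delta^{1/2})$. On $B(z_i,\delta)$ we use the coordinate $y=\delta^{-1}\exp_{z_i}^{-1}$. Let $g_\delta=e^{2f}g_0$, with $f$ of mean zero, be the metric such that $-K\,dA$ is $\theta\beta(y)\,dy$ on each of these balls and vanishes elsewhere. Set $l=\delta^{3/4}$. We can choose the $z_i$ so that the following two properties hold.

\begin{itemize}
\item[(i)] $\|f\|_{C^1}\leq C\delta^{1/2}$.
\item[(ii)] For $p\in M$ above $z$, let $(t_i,b_i)$ be the values of $\lambda(p)$ and $\lambda'(p)$ on $\exp_z^{-1}z_i$. Uniformly in $p$ and $|b|\leq l$,
$$\sum_{0\leq t_i\leq l}\frac\theta\delta\,G\Big(\frac{b-b_i}\delta\Big)=\kappa(p)\,l+o(l),$$
where the sum is over the $z_i$ near $z$.
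\end{itemize}

Indeed, by Green's formula, $df(z)=\theta\sum_iF_z(z_i)$, where $F_z$ has mean zero and $|F_z|\leq C/(\delta+d(z,\cdot))$. In (ii), the expected value is $\kappa(p)l+o(l)$, and the sum involves $O(l/\delta)$ cells, each contributing $O(\delta)$. By (\ref{hoeff}), deviations of size $\delta^{1/2}$ in (i) and $l\delta^{1/10}$ in (ii) have probability at most $C\exp(-c\delta^{-1/20})$. It suffices to test the parameters in a net whose cardinality is a power of $1/\delta$.

\subsection{The new wave form}
By (i) and Lemma \ref{correct}, there is a form $\tilde\lambda=\lambda+O(\delta^{1/2})$ which is closed for $g_\delta$. On $B(z_i,\delta)$, measure angles in a frame for which the connection form $a$ of $g_\delta$ is rotation invariant and tangential, so that $|a|=O(\theta)$ in the coordinate $y$. This frame is within $O(\delta^{1/2})$ of the coordinate frame.

The annulus $r_0\leq|y|\leq1$ is flat, with holonomy $\theta\asymp\delta^2$. So $\tilde\lambda$ has a primitive $u^1$ there, and $\lambda_{g_\delta}$ has a primitive $u^0$. We claim that
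\begin{equation}\label{prim}
u^j=\delta\Lambda^j(p)(y)+O(\delta^{3/2})\qquad(j=0,1).
\end{equation}
A mode of one of these forms reads $\zeta=\delta\Lambda^j_m(dy)+O(\delta^{3/2})$, and $d\zeta=\pm ima\wedge\zeta$ on the whole disc. By symmetry, $\int a\wedge dy=0$. Stokes' theorem gives $\oint\zeta=O(\theta\delta^{3/2})$ on the circle $|y|=1$. This integral is also $\pm im\theta$ times the mean of the primitive on the circle. So this mean is $O(\delta^{3/2})$, and (\ref{prim}) follows by integration.

Let $\chi_0$ equal $1$ for $|y|\leq2r_0$ and $0$ for $|y|\geq3r_0$. Let $\chi_1$ equal $0$ for $|y|\leq\frac12$ and $1$ near $|y|=1$. We define $\lambda^\delta$ to be $\lambda_{g_\delta}$ on the cores, $\tilde\lambda$ outside the balls $B(z_i,\delta)$, and on each annulus the horizontal differential of
$$\delta w_{z_i}+\sum_{j=0,1}\chi_j\big(u^j-\delta\Lambda^j(p)(y)\big).$$
This form is smooth and closed. Let $W$ be $\delta(w_{z_i}-\Lambda^1(p)(y))$ on $B(z_i,\delta)$, and $0$ elsewhere. By (\ref{prim}),
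\begin{equation}\label{cloak}
\lambda^\delta=\lambda+d_zW+O(\delta^{1/2}),
\end{equation}
with all derivatives in $p$. Hence $(g_\delta,\lambda^\delta)$ is a wave form with cores. Its coefficients $\mu^\delta$ and $\kappa^\delta$ are bounded independently of $\delta$.

\subsection{Proof of Theorem \ref{cores}}
Consider an orbit segment $c$ of length $l$ for $\lambda^\delta$, starting from $p$ above $z$. We use exponential coordinates $x$ at $z$, and freeze the angle at $p$ in $W$. Let
$$\Theta(x)=\big(\lambda(p)(x)+W,\ \lambda'(p)(x)+W'\big).$$
This map is a local diffeomorphism, by (W3) for the local model. It is linear outside the balls $B(z_i,\delta)$ and near their boundaries, so it is injective. On the core of centre $z_i$ it is, up to $o(\delta)$, an isometry sending $z_i$ to $(t_i,b_i)$.

By (i), the angle varies by $O(\delta^{1/2}l)$ along $c$. By (\ref{cloak}) and the definition of $Y$,
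$$\Theta(c(t))=\Theta(z)+(t,0)+O(\delta^{1/2}l),$$
and $\delta^{1/2}l=o(\delta)$. Three consequences follow.
\begin{itemize}
\item The displacement along $c$ is $lY(p)+o(l)$.
\item Up to $o(l)$, the integral of $\mu^\delta$ is minus the variation of $\lambda''(p)(x)+W''$. It is therefore $\mu(p)l+o(l)$.
\item Let $b$ be the second coordinate of $\Theta(z)$. Each of the $O(l/\delta)$ cores near $c$, except for boundedly many near its ends, contributes $\frac\theta\delta G(\frac{b-b_i}\delta)+o(\delta)$ to the integral of $\kappa^\delta$. By (ii), this integral is $\kappa(p)l+o(l)$.
\end{itemize}
The connections converge by (i). So orbit segments of bounded length subconverge to orbit segments of $Y$. Along them, the bounded coefficients of (\ref{jacobi}) converge weakly, and the Jacobi matrices converge. \qed

\section{Cyclic Higgs bundles of large rank}\label{stoda}

In this section and the next, $(g,\lambda)$ is a fixed wave form with cores, and $\Omega_s$ is the complement of the balls $B(z_i,sr)$. We put
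$$n=2N,\qquad\tau=(\log n)^3,\qquad R=n\sqrt\tau .$$
A quantity is {\em negligible} if it is $O(n^{-k})$ for every $k$.

\subsection{The differential}
\begin{lemma}\label{diff}
For large $n$, there is a holomorphic $n$-differential $q$ whose zeros all lie in the cores, with an odd number $N_1$ of them in the first core, and such that
$$\psi=\frac1n\log\big((4/R^2)^n|q|_g^2\big)$$
satisfies $\psi\leq n^{-1/5}$ everywhere, and $\psi\geq-n^{-1/5}$ outside the $n^{-10}$-neighbourhood of the zeros.
\end{lemma}
\proof The Abel--Jacobi images of the effective divisors of some fixed degree $N_0$, supported in the first core, cover the Jacobian. This is because the Jacobian is a compact connected group, and these images have interior points once the degree reaches the genus.

Cut the cores into $O(n^{2/3})$ pieces of diameter at most $n^{-1/3}$. Distribute points among them according to the measure $-nK\,dA/2\pi$, rounding down and keeping $O(n^{2/3})$ points in reserve. Use the reserve to fix the parity of $N_1$ and the class of the divisor $D$. We get $q$, which we scale so that $\psi$ has mean zero. Then $\Delta\psi=\frac{4\pi}n\delta_D+2K$, and this measure is $O(n^{-1/3})$ as a functional on Lipschitz functions.

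Truncate the logarithmic pole of the Green function at distance $n^{-1/9}$. The truncated function contributes $O(n^{-2/9})$ to $\psi$, and so does the remainder integrated against $K$. The remainder integrated against $\frac{4\pi}n\delta_D$ is nonpositive. A ball of radius $n^{-1/9}$ has mass $O(n^{-2/9})$ for this measure, so this last term is $O(n^{-2/9}\log n)$ at distance $n^{-10}$ or more from the zeros. \qed

\subsection{The Toda equations}
We recall the following from \cite{H1,Ba}. Let $\mathcal K$ be the canonical bundle, $L_k=\mathcal K^{(n+1-2k)/2}$ and $E=\bigoplus_{k=1}^nL_k$. The Higgs field $\varphi$ has components $\varphi_k=1:L_k\to L_{k+1}\mathcal K$ for $1\leq k<n$, and $\varphi_0=q:L_n\to L_1\mathcal K$. The harmonic metric is diagonal. Let $A$ be its Chern connection and $\Phi=\varphi+\varphi^*$. Then $d_A^*\Phi=0$, and $d_A-\Phi$ is flat, with Hitchin holonomy in $Sp(n,\R)$.

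Define $v_k=e^{u_k}$, for $k\in\mathbb Z/n$, by $|\varphi_k(w)|=\frac R2\sqrt{v_k}\,|w|_g$. Then $v_k=v_{n-k}$ and $\sum_ku_k=n\psi$. Hitchin's equation reads
\begin{equation}\label{toda}
\Delta u_k+R^2(v_{k+1}-2v_k+v_{k-1})=2K,
\end{equation}
where for $k=0$ we stay away from the zeros of $q$.

\begin{proposition}\label{todaest}
As $n\to\infty$:
\begin{itemize}
\item[\rm(a)] $v_0\leq v_1\leq\dots\leq v_N$.
\item[\rm(b)] $u_N\to0$ in $C^2(S)$. Uniformly for $|j|\leq n/4$,
$$R^2(u_{N+j}-u_N)=(K+o(1))j^2,\qquad R^2|d(u_{N+j}-u_N)|\leq C\sqrt\tau\,j^2 .$$
\item[\rm(c)] For $s>1$, the functions $u_k-\psi$ are negligible on $\Omega_s$, with all their derivatives.
\end{itemize}
\end{proposition}

\subsubsection{Monotonicity}
Assertion (a) is due to Dai and Li \cite{DL}. Here is a short proof. Let $e_k=v_k-v_{k-1}$, so that $\Delta(u_k-u_{k-1})=R^2(2e_k-e_{k+1}-e_{k-1})$, with $e_0=-e_1$ and $e_{N+1}=-e_N$. Put $I_k=\int\min(e_k,0)$ for $1\leq k\leq N$, and $I_0=-I_1$, $I_{N+1}=-I_N$. Integrating Kato's inequality for $\min(u_k-u_{k-1},0)$ shows that $I_k$ is concave in $k$. With these boundary values it is nonnegative, hence zero.

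\subsubsection{Barriers}
For $1\leq k\leq N$, let $W_k=u_k+\dots+u_{n-k}$, and put $W_{N+1}=-W_N$. Then $2u_k=W_k-W_{k+1}$, $u_0=n\psi-W_1$, and
\begin{equation}\label{weq}
\Delta W_k=2(n-2k+1)K+2R^2(v_k-v_{k-1}).
\end{equation}
For $0\leq k\leq n$, put
$$\bar u_k=K\,\frac{(k-N)^2-n^2/12}{R^2},\qquad
u_k^\pm=\Big(K\mp\frac{C_1}\tau\Big)\frac{(k-N)^2-n^2/12}{R^2}\pm\frac1{\tau^2},$$
and let $W_k^\pm$ be the corresponding sums. These profiles are $O(1/\tau)$ in $C^\infty$, and $R^2(u^\pm_k-u^\pm_{k-1})=-(K\mp C_1/\tau)(n-2k+1)$. If we substitute $u^\pm$ in (\ref{weq}), the left side minus the right side is therefore $(n-2k+1)(\mp2C_1+O(1))/\tau$. We fix $C_1$ so that this has the sign $\mp$.

Suppose $W_k-W_k^+$ has a positive maximum over $(z,k)$. At that point $u_k\geq u_k^+$ and $u_{k-1}\leq u_{k-1}^+$. For $k=1$, the second inequality uses $n\psi\leq\sum_{0}^{n-1}u_j^+$, which follows from Lemma \ref{diff}. So $\Delta(W_k-W_k^+)>0$, which is absurd. Hence $W_k\leq W_k^+$, and by (a) all $u_k$ are at most $C/\tau$.

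Now $W_1=n\psi-u_0\geq-n^{4/5}-1$ outside the neighbourhood of Lemma \ref{diff}. The components of this neighbourhood have diameter $O(n^{-9})$, and $\Delta W_1\leq CR^2$. So $W_1\geq-n^{4/5}-2\geq W_1^-$ everywhere. The maximum principle, used as above for $k\geq2$, gives $W_k\geq W_k^-$.

Consequently $u_N=\bar u_N+O(\tau^{-2})$, and the averages of $u-\bar u$ over windows of about $n/\sqrt\tau$ consecutive indices in $[1,N]$ are $O(\tau^{-3/2})$. By (a), $u_k$ lies between the average on the window to its left and either the average on the window to its right or $u_N$. Thus
\begin{equation}\label{czero}
u_k-\bar u_k=O(\tau^{-3/2})\qquad(n/8\leq k\leq7n/8).
\end{equation}

\subsubsection{Proof of (b)}
Use the variables $x=\sqrt\tau z$ and $s=k/n$. Derivatives in $s$ now mean difference quotients of step $1/n$. The function $f=\tau(u-\bar u)$ satisfies
$$(\Delta_x+\partial_s^2)f=-\Delta\bar u-\tau^{-1}\partial_s^2\,Q(f+\tau\bar u),\qquad Q(y)=\tau^2\big(e^{y/\tau}-1-y/\tau\big).$$
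The functions $Q$ are bounded in $C^\infty$ on bounded sets. The interior Schauder estimates hold for $\Delta_x+\partial_s^2$ with constants independent of the step: Campanato's proof applies unchanged to difference quotients (see also \cite{T}).

Let $\|\cdot\|$ be the weighted interior $C^{3,1/2}$ norm on the product of a unit ball with $[\frac18,\frac78]$. Since $f+\tau\bar u$ is bounded, the chain rule and interpolation give $\|Q(f+\tau\bar u)\|\leq C(1+\|f\|)$. Hence
$$\|f\|\leq C\sup|f|+C\tau^{-1}(1+\|f\|),$$
and $\|f\|\to0$ by (\ref{czero}). In the original variables, this says that $u_N\to0$ in $C^2$, and that $R^2(u_{k+1}-2u_k+u_{k-1})$ is $2K+o(1)$ with gradient $O(\sqrt\tau)$, for $|k-N|\leq n/4$. Summing twice and using $u_{N+j}=u_{N-j}$ gives (b).

\subsubsection{Proof of (c)}
Outside the cores, $\psi$ is harmonic and $K=0$. We work on a fixed set $\Omega_{s'}$, with $1<s'<s$. Let $\tilde v_k=v_ke^{-\psi}$. These functions are bounded and their product is one. So
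$$\mathcal E=\sum_k(\tilde v_k-1)=\sum_k(\tilde v_k-1-\log\tilde v_k)$$
lies between $0$ and $Cn$. We have $\mathcal E\leq Cn(\tilde v_N-\tilde v_0)^2$. This is clear if $\tilde v_0<\frac12$, since $\tilde v_N\geq1$. Otherwise it follows from $\tilde v-1-\log\tilde v\leq C(\tilde v-1)^2$. By (\ref{toda}) and the Cauchy--Schwarz inequality,
$$\Delta\mathcal E\geq R^2e^\psi\sum_k(\tilde v_{k+1}-\tilde v_k)^2\geq c\,\frac{R^2}n(\tilde v_N-\tilde v_0)^2\geq c'\tau\,\mathcal E .$$
So $\mathcal E\leq Cne^{-c''\sqrt\tau}$ on $\Omega_s$, which is negligible. Elliptic estimates for (\ref{toda}) lose only powers of $n$, and (c) follows. \qed

\section{A Quantisation Theorem}\label{squant}

To a matrix $P\in SL(2,\R)$ with positive entries we associate the compact operator $\mathcal T(P)$ on $L^2(\R)$ with kernel
\begin{equation}\label{mehler}
(2\pi P_{12})^{-1/2}\exp\Big(-\frac{P_{22}x^2-2xx'+P_{11}x'^2}{2P_{12}}\Big).
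\end{equation}
By Mehler's formula, if $\kappa$ is not identically zero on an orbit segment $c$, then $\mathcal T(P(c))$ is the evolution operator along $c$ of
\begin{equation}\label{osc}
\partial_tf=\tfrac12(\mu\,\partial_x^2f-\kappa\,x^2f).
\end{equation}

\begin{theorem}\label{quant}
Let $(g,\lambda)$ have cores. For large even $n$, there exist
\begin{itemize}
\item a flat connection on $E$ whose holonomy $\rho_n$ is a Hitchin representation in $Sp(n,\R)$,
\item wave forms $(g_n,\lambda_n)$ approximating $(g,\lambda)$,
\item for each $p\in M$ above $z$, an isometric embedding of $E_z$ in $L^2(\R)$, defined up to a phase,
\end{itemize}
with the following property. Let $c_n$ be orbit segments of $\lambda_n$, of lengths $T_n$, converging to a segment $c$ on which $\kappa$ is not identically zero. Then $e^{-RT_n}$ times the parallel transport along $c_n$ converges in operator norm to $\mathcal T(P(c))$, for a suitable choice of phases.
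\end{theorem}
Here an operator between subspaces of $L^2(\R)$ is extended by zero on the orthogonal complement.

\subsection{An almost flat connection}
Let $g_n=e^{\chi u_N+(1-\chi)\psi}g$, where $\chi$ is a fixed function equal to $1$ on the balls $B(z_i,1.2r)$ and to $0$ on $\Omega_{1.4}$. By Proposition \ref{todaest}, $g_n$ differs negligibly from $v_Ng$. It converges to $g$ in $C^2(S)$, and in $C^\infty$ on $\Omega_s$ for $s>1$. It is flat on $\Omega_{1.4}$, with holonomy $2\pi N_1/n$ around the first core.

The form $\xi=\lambda-\lambda_g$ is supported in $\Omega_2$, and $d_{g_n}\xi\to0$ in $C^\infty$. By Lemma \ref{correct}, we can make it closed for $g_n$ by adding a form that tends to $0$, in $C^\infty$ on $\Omega_{1.4}$. On the annuli of radii $1.5r$ and $2r$ this correction is closed, so it has a primitive, which tends to $0$. We cut off this primitive. This gives closed forms $\xi_n$, supported in $\Omega_{1.6}$, converging to $\xi$ in $C^\infty$. The wave forms $\lambda_n=\lambda_{g_n}+\xi_n$ approximate $\lambda$.

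For a direction $p$, let $U(p)$ be the unitary endomorphism with components $\varphi_k(p)/|\varphi_k(p)|$. The component $k=0$ is only used away from the zeros of $q$. We have $U(e^{is}p)=e^{is}U(p)$. For a sum of modes $\zeta$, put
$$\hat\zeta=\sum_m\zeta_m(p)\,U(p)^{-m}.$$
This does not depend on $p$. If $\zeta$ is real, $\hat\zeta$ is Hermitian. In the eigenbasis of $U$ it is diagonal, with entries $\zeta(p_1),\dots,\zeta(p_n)$, where the $p_i$ are the $n$ directions on which $q$ is positive.

Let $\mathfrak g$ be the adjoint bundle, with fibre $\mathfrak{sp}(n,\R)$. The bundle $E$ has a parallel orthogonal form and a parallel symplectic form, both pairing $L_k$ with $L_{n+1-k}$. The Hermitian elements of $\mathfrak g$ are the Hermitian endomorphisms that are symmetric for the first form and skew for the second. Since $v_k=v_{n-k}$, the endomorphism $U$ has these two symmetries, and so do its odd powers. Hence $\hat\xi_n$ takes values in $\mathfrak g$. For $t\in[0,1]$, set
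$$\Phi_t=\Phi+tR\,\hat\xi_n,\qquad \nabla_t=d_A-\Phi_t .$$

The $k$-th component of $U(p)$ is parallel when $p$ is parallel for the metric $v_kg$. By Proposition \ref{todaest}(c), the following hold on $\Omega_{1.2}$ up to negligible errors: $U$ is parallel along $g_n$-horizontal curves, and
\begin{equation}\label{abelian}
\Phi_t=R\,\big((1-t)\hat\lambda_{g_n}+t\hat\lambda_n\big).
\end{equation}
The form $\xi_n$ is closed and the powers of $U$ commute. So the curvature of $\nabla_t$ is negligible, and it vanishes for $t=0$.

\subsection{A flat connection}

\begin{lemma}\label{inverse}
On $\mathfrak g$-valued forms, $d_{\nabla_t}$ has a right inverse $G_t$, from continuous two-forms to continuous one-forms. It depends continuously on $t$ and has norm at most $n^C$.
\end{lemma}
\proof We use Hilbert--Schmidt norms. Up to Hodge stars, the adjoint of $d_{\nabla_t}$ is $\mathcal Ds=d_As+[\Phi_t,s]$. In $L^2$,
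$$\|\mathcal Ds\|^2=\|d_As\|^2+\|[\Phi_t,s]\|^2+\langle[d_A^*\Phi_t,s],s\rangle .$$
The last term comes from $tR\,d_A^*\hat\xi_n$, which is supported in $\Omega_{1.6}$. Let $s_{ij}$ be the entries of $s$ in the eigenbasis of $U$. Up to a negligible multiple of $|s|^2$, the integrand of the last term is at most $CR\sum d(p_i,p_j)|s_{ij}|^2$ in absolute value. By (\ref{abelian}) and Lemma \ref{chord}, that of the middle term is at least $cR^2\sum d(p_i,p_j)^2|s_{ij}|^2$ there. Since $R\,d(p_i,p_j)\geq2\pi\sqrt\tau$ for $i\neq j$, we get
\begin{equation}\label{bochner}
\|\mathcal Ds\|^2\geq\|d_As\|^2+\tfrac12\|[\Phi_t,s]\|^2-\epsilon_n\|s\|^2,
\end{equation}
with $\epsilon_n$ negligible.

Consider the annulus of radii $1.4r$ and $1.6r$ around the first core. There, $[\Phi_t,s]$ bounds the off-diagonal part of $s$. The diagonal part is a function of $p_i$, which is odd because $s$ is skew for the symplectic form. Its Fourier modes on $\mathbb Z/n$ therefore have odd indices $m$, and holonomies $e^{2\pi imN_1/n}$. As $mN_1$ is odd and $n$ is even, these are at distance at least $1/n$ from $1$. So the norm of $s$ on the annulus is at most $Cn(\|d_As\|+\|[\Phi_t,s]\|)$, up to a negligible multiple of $\|s\|$. The Poincar\'e inequality for $|s|$ extends this bound to $S$. With (\ref{bochner}), we obtain $\|s\|\leq Cn\|\mathcal Ds\|$.

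Let $G_t=d_{\nabla_t}^*(d_{\nabla_t}d_{\nabla_t}^*)^{-1}$. The connection $A$ is diagonal, with curvature $O(R^2)$. In local Coulomb gauges for the line bundles $L_k$, all coefficients of $\mathcal D^*\mathcal D$ are bounded by powers of $n$. The local $W^{2,4}$ estimates then turn the $L^2$ bound into the stated one. \qed

The curvature of $\nabla_t+G_te$ is $F(\nabla_t)+e+G_te\wedge G_te$. Since $F(\nabla_t)$ is negligible, the contraction principle gives a negligible $e_t$ for which this vanishes. It is continuous in $t$, smooth on $S$ by elliptic regularity, and zero for $t=0$. The holonomies form a path in $\mathrm{Hom}(\Gamma,Sp(n,\R))$ starting at a Hitchin representation. So the holonomy $\rho_n$ at $t=1$ is Hitchin.

\subsection{Proof of Theorem \ref{quant}}
Given $p$, choose unit vectors $e_k\in L_k$ with $U(p)e_k=e_{k+1}$ for $1\leq k<n$. They are unique up to a common phase. Put $x_k=(k-N)/\sqrt R$, and send $e_k$ to the normalised indicator function of $[x_{k-1},x_k)$. This is the embedding. Note that $x_n=N/\sqrt R$ tends to infinity.

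Along $c_n$, choose $e_N$ parallel for $A$. After multiplication by $e^{-Rt}$, parallel sections solve $\dot f=\mathcal H_nf$, where, up to a negligible error,
$$\mathcal H_n=\Phi_1(\dot c_n)-R-iB .$$
Here $B$ is real and diagonal, and $B_N=0$. Up to a negligible error, $B_{k+1}-B_k$ is the difference between the connection forms of $v_kg$ and $v_Ng$. By Proposition \ref{todaest}(b), $B_k=O(|x_k|^3\sqrt{\tau/R})$ up to such an error, for $|k-N|\leq n/4$. So $B$ tends to $0$ on bounded sets of $x$.

\subsubsection{Energy}
On $\Omega_{1.4}$, we have $\Phi_1(\dot c_n)\leq R$ up to a negligible error. This follows from (\ref{abelian}), because $\lambda_n(p')(\dot c_n)\leq1$ for all $p'$.

On the balls $B(z_i,1.6r)$, the form $\lambda_n$ is round, so $\dot c_n$ is the $g_n$-unit vector in the direction $p$. Let $w_k=\sqrt{v_k/v_N}\leq1$. Up to a negligible error,
\begin{equation}\label{energy}
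-\mathrm{Re}\langle\mathcal H_nf,f\rangle\geq\frac R2\sum_{k=1}^{n-1}w_k|f_{k+1}-f_k|^2+\frac R2\sum_{k=1}^n(2-w_k-w_{k-1})|f_k|^2 .
\end{equation}
Thus the evolution operators $\mathcal T_n(t,s)$ of $\mathcal H_n$ have norm at most $1+o(1)$.

Suppose that $K\leq-c_0<0$ at the point considered. By Proposition \ref{todaest}(a) and (b), we have $w_k\geq\frac12$ for $|k-N|\leq n/4$, and $R(1-w_k)\geq c\min(x_k^2,n^2/R)$ for all $k$. By the Kolmogorov--Riesz criterion, a bounded sequence on which the right side of (\ref{energy}) is bounded is then relatively compact in $L^2(\R)$.

\subsubsection{Strong convergence}
Let $f$ be smooth with compact support, and sample it at the points $x_k$. On its support, $U(p)^{-1}$ is the translation by $1/\sqrt R$.

On $\Omega_{1.4}$, the modes of $\lambda_n(\dot c_n)$ at $p$ have sum $1$, first moment $0$ and second moment $\mu_n$. By Taylor's formula, $\mathcal H_nf=\frac12\mu\,\partial_x^2f+o(1)$. On the balls $B(z_i,1.6r)$, we have $R(w_k-1)=\frac12Kx_k^2+o(1)$, so $\mathcal H_nf=\frac12(\partial_x^2f+Kx^2f)+o(1)$. In both cases, $\mathcal H_nf$ converges to the right side of (\ref{osc}), uniformly in time.

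Equation (\ref{osc}) preserves the dense space spanned by products of polynomials and Gaussians. Cut off such a solution far away and sample it. By Duhamel's formula and the norm bound, $\mathcal T_n(t,s)$ converges strongly to the evolution operator $\mathcal T(t,s)$ of (\ref{osc}), uniformly in $s\leq t$. The same argument applies to the adjoints.

\subsubsection{Norm convergence}
Let $f_n$ be a bounded sequence converging weakly to $f$. On some fixed time interval, $K\leq-c_0$ along $c_n$. Integrating (\ref{energy}), we find times $t_n$ in this interval at which its right side is bounded on $\mathcal T_n(t_n,0)f_n$. After extraction, $t_n\to t$ and these vectors converge in norm. By the strong convergence of the adjoints, their limit is $\mathcal T(t,0)f$. By strong convergence, $\mathcal T_n(T_n,0)f_n$ then converges in norm to $\mathcal T(P(c))f$. Since $\mathcal T(P(c))$ is compact, this proves convergence in operator norm. \qed

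\section{Proof of Theorem \ref{main}}\label{sproof}

Fix $\epsilon>0$ and $j_0$. By a diagonal argument, it is enough to find, for all large even $n$, a representation with $|\ell_j^{\rho_n}-\ell|\leq\epsilon\ell$ for $j\leq j_0$.

Write $\ell(\gamma)=\int_\gamma\alpha$. Average $\alpha$ under the flip, approximate it uniformly by a smooth flip invariant function, average it along the flow over a long symmetric interval, and multiply it by its entropy. This changes $\ell$ by a factor arbitrarily close to one. So we may assume that $\alpha$ is as in Section \ref{sreal}. Let $\lambda_*$ and $h$ be given by Theorem \ref{realise}. Below, $O(\cdot)$ depends only on $\lambda_*$, $h$, $\alpha$ and $j_0$.

\subsection{Exterior powers}
Let $c$ be a long orbit segment of $\lambda_*$, and $P=P(c)$. By (\ref{entries}), $P_{12}$ is large, while $w=P_{22}/P_{12}$ and $w'=P_{11}/P_{12}$ stay in a fixed compact subset of $(0,\infty)$. Expanding (\ref{mehler}) gives
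$$\mathcal T(P)=(2\pi P_{12})^{-1/2}\sum_{k\geq0}\frac{P_{12}^{-k}}{k!}\,(x^ke^{-wx^2/2})\otimes(x^ke^{-w'x^2/2}).$$
Hence, for $j\leq j_0+1$,
\begin{equation}\label{wedge}
\Lambda^j\mathcal T(P)=c_j\,P_{12}^{-j^2/2}\big(f_w\otimes f_{w'}+O(1/P_{12})\big),
\end{equation}
where $c_j>0$ and $f_w$ is the wedge product of the functions $x^ke^{-wx^2/2}$ for $0\leq k<j$. The scalar products $\langle f_w,f_{w'}\rangle$ are Gram determinants for a Gaussian weight. So they are bounded below by a positive constant.

\subsection{Closed geodesics}
Fix a large $T$, and then a very small $\epsilon'$. We apply Theorems \ref{realise}, \ref{cores} and \ref{quant} in this order. By compactness, for all large even $n$ we get $\rho_n$ and $\lambda_n$ with the following property. Each orbit segment of $\lambda_n$ whose length is in $[T,2T]$ is $\epsilon'$-close to an orbit segment $c$ of $\lambda_*$, and its rescaled parallel transport is $\epsilon'$-close to $\mathcal T(P(c))$, up to a phase. The hypothesis on $\kappa$ in Theorem \ref{quant} holds because $P_{21}$ stays away from $0$.

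Let $\gamma\neq1$. A shortest curve in its free homotopy class, for the Finsler metric of $\lambda_n$, gives a closed orbit. Let $L$ be its length. Replacing $\gamma$ by a power, we assume $L\geq T$. Cut the orbit into $k$ segments with lengths in $[T,2T]$, and let $c_1,\dots,c_k$ be nearby segments for $\lambda_*$.

The segments $h(c_i)$ form a periodic pseudo-orbit of the geodesic flow, with small jumps, in the class of $\gamma$. By the Anosov closing lemma, it is shadowed by the closed geodesic of $\gamma$. With (\ref{entries}), this gives
\begin{equation}\label{sum}
\sum_i\log P_{12}(c_i)=\ell(\gamma)+O(k),\qquad k=O(\ell(\gamma)/T).
\end{equation}

Up to a phase, $e^{-RL}$ times the holonomy along the closed orbit is the product of the $k$ rescaled transports. If $\epsilon'$ is small enough in terms of $T$, their $j$-th exterior powers also have the form (\ref{wedge}). For large $T$, each of them maps the cone $\{f:|\langle f,f_{w'}\rangle|\geq c\|f\|\}$, where $c$ is a fixed small constant, into the corresponding cone of the next factor. On this cone it multiplies norms by $P_{12}^{-j^2/2}$, up to a bounded factor. Its operator norm has the same size. This determines the spectral radius of the product up to a factor $e^{O(k)}$.

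The holonomy is conjugate to $\rho_n(\gamma)^{\pm1}$, and both signs give the same eigenvalues. By (\ref{sum}),
$$\log(r_1\cdots r_j)=jRL-\frac{j^2}2\,\ell(\gamma)+O\Big(\frac{\ell(\gamma)}T\Big)\qquad(0\leq j\leq j_0+1).$$
The second difference in $j$ removes the large term $jRL$, and we obtain
$$\ell_j^{\rho_n}(\gamma)=\ell(\gamma)\big(1+O(1/T)\big)\qquad(1\leq j\leq j_0),$$
uniformly in $\gamma$. It remains to take $T$ large. \qed

\end{document}
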